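# The classification of Frobenius liftable pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which projective normal crossing pairs in characteristic $p$ lift modulo $p^2$ together with Frobenius. They are the free quotients $Y/G$ of toric fibrations over ordinary abelian varieties for which a Sylow $p$-subgroup of $G$ preserves a toric boundary containing the given divisor. This is a necessary and sufficient, logarithmic form of a conjecture of Achinger, Witaszek and Zdanowicz. We also prove that every such lifting extends to the full ring of Witt vectors.

## 1. Introduction

### 1.1. Which pairs lift with Frobenius?

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $(X,D)$ be a normal crossing (nc) pair over $k$. A *Frobenius lifting* over $W_n(k)$ or $W(k)$ is an nc pair $(\tilde X,\tilde D)$ lifting $(X,D)$, with a lifting $\tilde F$ of Frobenius such that $\tilde F^*\tilde D=p\tilde D$. The pair is *$F$-liftable* if it has one over $W_2(k)$.

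Achinger, Witaszek and Zdanowicz conjectured that a smooth projective $F$-liftable variety has a finite étale cover which is a toric fibration over an abelian variety [AWZ1, Conjecture 1]. This condition is not sufficient, even over an ordinary base, and they asked for an exact criterion [AWZ1, Remark 3.1.7]. They also raised the question whether Frobenius can lift modulo $p^2$ without lifting to $W(k)$ [AWZ1, Remark 3.1.6]. We settle both questions for projective pairs.

**Theorem 1.** *For a projective nc pair $(X,D)$, the following conditions are equivalent.*

1. *$(X,D)$ is $F$-liftable.*
2. *There is a finite étale Galois cover $Y\to X$, with group $G$, and a structure of toric fibration on $Y$ over an ordinary abelian variety, whose boundary contains the preimage of $D$ and is preserved by a Sylow $p$-subgroup of $G$.*
3. *There is a finite étale cover $X'\to X$ of degree prime to $p$, with $X'$ Frobenius split, and an nc divisor $E\subset X'$ containing the preimage of $D$, such that $\Omega_{X'}(\log E)$ becomes trivial on a finite étale cover.*
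4. *$(X,D)$ has a projective Frobenius lifting over $W(k)$.*

The conjecture is the implication (1)⇒(2) for $D=0$, with the Sylow condition omitted.

### 1.2. Earlier results

Mehta and Srinivas [MS] treated numerically trivial $K_X$. The conjecture was proved for homogeneous spaces in [AWZ1], following [BTLM], and for surfaces and certain Fano threefolds in [AWZ2]. Kanemitsu and Watanabe proved it for Fano varieties with nef tangent bundle [KW, Proposition 7.6].

For pairs, the closest result is [AWZ1, Theorem 5.1.1], which we use. It says that three conditions on a projective nc pair $(X,E)$ are equivalent:

- it is $F$-liftable and $K_X+E\equiv0$;
- $X$ is Frobenius split and $\Omega_X(\log E)$ is trivial on a finite étale cover;
- a finite étale cover is a toric fibration over an ordinary abelian variety, with boundary the preimage of $E$.

Ishizuka and Shimomoto [IS] descend Frobenius liftings over $W(k)$ along étale covers of degree prime to $p$, under cohomological vanishing hypotheses. Theorem 1 shows that existence descends without those hypotheses.

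### 1.3. Further results

Condition (4) follows from a stronger statement.

**Theorem 2.** *Every Frobenius lifting of a projective nc pair over $W_n(k)$ extends to a projective Frobenius lifting over $W(k)$.*

For projective bundles, the criterion becomes a statement about modular representations.

**Theorem 3.** *Let a finite group $G$ act freely on an ordinary abelian variety $A$, and let $V\neq0$ be a finite-dimensional $kG$-module. Then $(A\times\mathbf P(V))/G$ is $F$-liftable if and only if a Sylow $p$-subgroup of $G$ permutes a basis of $V$.*

For $G=\mathbf Z/p$, all Jordan blocks must therefore have size $1$ or $p$. For $p>2$ this recovers the non-liftable surface of [AWZ1, Remark 3.1.7]. For $p=2$ that surface is $F$-liftable.

### 1.4. Methods

As in [AWZ1, §6], we study the forms fixed by $\xi=d\tilde F/p$ along rational curves. Minimal curves sweep out projective spaces, by Mori's method. Hwang [H] used a flat structure in a similar way in characteristic zero.

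The main geometric difficulty is to exclude wild monodromy among these projective spaces. We do this with non-archimedean discs, in the spirit of [KY]. Invariant theory, used much as in [AK], then produces a $\mathbf G_m$-action, and we argue by induction. The Sylow condition comes from a normal form for Cox coordinates and a characterization of permutation modules.

### 1.5. Outline of the paper

Section 2 contains preliminaries. Sections 3 and 4 construct a fibration by projective spaces, and Section 5 constructs a toric structure. Section 6 makes that structure equivariant and proves Theorem 3 and the equivalence of (1)–(3). Section 7 proves Theorem 2.

### 1.6. Notation and conventions

Varieties are irreducible. We write $K=k(X)$, $n=\dim X$ (until Section 7), $C$ for the Cartier operator, and $B^1=F_*\mathcal O/\mathcal O$. A superscript $(p)$ denotes Frobenius twist. A *split toric fibration* is a bundle $U\times^TP\to A$, where $U$ is a torsor under a split torus $T$ and $P$ is a toric $T$-variety. For standard facts on rational curves, including bend-and-break and the Miyaoka–Mori criterion, see [Ko, Chapter II].

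## 2. Preliminaries

### 2.1. Cartier splittings

A *Cartier splitting* of a smooth variety $X$ is an additive map $\xi\colon\Omega_X\to\Omega_X$ with
$$\xi(a\omega)=a^p\xi(\omega),\qquad d\xi(\omega)=0,\qquad C\xi(\omega)=\omega .$$
We use the same term for function fields and smooth morphisms. The map $\xi$ acts $p$-linearly on every pull-back $f^*\Omega_X$. We recall the following from [AWZ1, 3.2.1, 3.2.7, 3.3.1, 3.3.2].

- An nc pair is $F$-liftable if and only if some Cartier splitting preserves $\Omega_X(\log D)$. Such splittings form an affine space.
- The section $\det\xi$ of $\omega_X^{1-p}$ is a Frobenius splitting. In particular, locally it lies in no Frobenius power $I^{[p]}$ of a proper ideal. A proper Frobenius split variety has $H^*(B^1)=0$.
- The $\xi$-fixed covectors form a separated étale $X$-scheme. Hence a fixed section of $f^*\Omega_X$ deforms with $f$. On a connected scheme, a fixed section that vanishes at one point vanishes identically.

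Fixed vectors that are independent over $\mathbf F_p$ are linearly independent. The fixed forms over $K^{\rm sep}$ make up an $n$-dimensional $\mathbf F_p$-space $\mathbb V$. Each is closed and fixed by $C$, so it has the form $d\log u$.

### 2.2. Invariant valuations

For a divisorial valuation $v$ of $K$, let $\Omega_v$ be the $\mathcal O_v$-module spanned by all forms $d\log u$. Call $v$, or the corresponding prime divisor, *invariant* if $\xi(\Omega_v)\subset\Omega_v$.

In that case $\det\xi$ is a unit on $\Omega_v$, because $C$ cannot send a regular top form to one with a pole. So $\mathbb V$ is unramified at $v$ and spans $\Omega_v$ over the strict henselization.

**Lemma 2.2.1.** *Let $K/K'$ be a separable extension of function fields with $\xi(\Omega_{K'})\subset\Omega_{K'}$. Suppose that $v$ is invariant and has nontrivial restriction $v'$ to $K'$. Then $v'$ is invariant, and $\Omega_{v'}\otimes\mathcal O_v\to\Omega_v$ is split injective.*

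*Proof.* Let $K''/K'$ be the Galois extension cut out by the fixed forms of $K'$. Then $KK''/K$ is unramified at $v$. Extend $v$, and let $v''$ be its restriction to $K''$.

A basis of the fixed forms of $K'$ consists of logarithmic forms, so it lies in $\Omega_{v''}$. It is independent modulo the maximal ideal in $\Omega_v$, so it is a basis of $\Omega_{v''}$.

For $g$ in the inertia group, $gu/u$ has a root of unity as residue. Thus $g$ acts trivially on $\Omega_{v''}$ modulo the maximal ideal, and hence on the fixed forms. So $K''/K'$ is unramified at $v'$, and both assertions descend. ∎

### 2.3. Toric fibres

Let $P\to S$ be an étale-locally trivial bundle of smooth projective toric varieties. The fibres have no global one-forms. A Cartier splitting of $P$ therefore preserves $\Omega_S$ and induces a relative Cartier splitting.

**Lemma 2.3.1.** *Étale-locally on $S$, a relative Cartier splitting extends uniquely to a homogeneous one on the Cox algebra $\mathcal O_S[x_1,\dots,x_N]$.*

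*Proof.* Locally on $P$, extend it to the universal torsor by fixing $d\log$ of the torus coordinates. Homogeneous extensions form a torsor under a sum of copies of $B^1_{P/S}$, which has no cohomology on the fibres. The complement of the universal torsor in $\mathbf A^N_S$ has codimension at least two. ∎

Let $P=\mathbf P(V)$ be the space of lines in $V$. For $x\in V^\vee$, the form $\xi(dx)$ is closed and has coefficients of degree $p-1$. Hence the transpose of $\xi$ at $y\in V$ is $u\mapsto m(y,\dots,y,u)$, for a unique symmetric $p$-linear map $m\colon V^p\to V^{(p)}$. Cartier's formula
$$(C\omega)(w)^p=\omega(w^p)-w^{p-1}(\omega(w)) \tag{2.3.1}$$
shows that $C\xi=1$ amounts to
$$m(u,\dots,u)=u^{(p)}. \tag{2.3.2}$$
Such tensors $m$ form an affine variety $\mathcal T$ with a $PGL(V)$-action. An *ideal* of $m$ is a subspace $I$ with $m(I,V,\dots,V)\subset I^{(p)}$.

**Lemma 2.3.2.** *The scheme of ideals is finite and unramified over $\mathcal T$.*

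*Proof.* It is projective over $\mathcal T$. By (2.3.2), an ideal $I$ equals $\{u:m(u,V,\dots,V)\subset I^{(p)}\}$. A first-order deformation of $I$ does not change $I^{(p)}$, so it is trivial. ∎

### 2.4. Affine lines

The next lemma is an open analogue of the non-uniruledness theorem of [PZ].

**Lemma 2.4.1.** *Suppose that a smooth variety $Y$ has a Cartier splitting with nowhere vanishing determinant. Then no nonconstant map $\mathbf A^1_\kappa\to Y$, over any extension field $\kappa$, meets the generic point of $Y$.*

*Proof.* Otherwise there is a dominant, generically finite map $\operatorname{Spec}R=\mathbf A^1\times S\to Y$, with $S$ smooth and affine. A $\mu_{p-1}$-cover of $Y$ carries a nowhere vanishing top form $\alpha$ with $C\alpha=\alpha$. After an étale cover of $S$, our map lifts to it.

Let $R'\subset R$ be the ring of elements separable over $k(Y)$. It is normal and contains $R^q$ for some power $q$ of $p$. The form $\alpha$ pulls back to a nonzero $C$-fixed section of $\omega_{R'}$.

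Now $C$ is the trace of Frobenius. Its high powers on $\omega_{R'}$ therefore factor through the trace $\omega_{R'}\to\omega_{R^q}$, followed by high powers of $C$ on $\omega_{R^q}\simeq\omega_R$. On $\omega_R$ the operator $C$ is locally nilpotent, since it lowers the degree in the coordinate of $\mathbf A^1$. This is a contradiction. ∎

## 3. Rational curves

In Sections 3–5, $X$ is smooth and projective with a Cartier splitting $\xi$. Let $D_\xi$ be the union of the invariant prime divisors of $X$. They all lie in the zero locus of $\det\xi$.

### 3.1. Invariant divisors

Let $\mathcal I\subset\mathbf P(\Omega_X)$ be the closed subscheme of cotangent lines $(x,[dz])$, with $z\in\mathfrak m_x\setminus\mathfrak m_x^2$, such that
$$\xi(dz)\equiv z^{p-1}dz\pmod{\mathfrak m_x^p\Omega_X}. \tag{3.1.1}$$
The condition depends only on the line. A prime divisor $\{z=0\}$ is invariant exactly when $\xi(dz)\in z^{p-1}dz+z^p\Omega_X$; the leading coefficient is forced by $C\xi=1$. Equivalently, its general conormal lines lie in $\mathcal I$.

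Replacing $z$ by $z+\varepsilon z'$ leaves the left side of (3.1.1) unchanged and adds $\varepsilon\,d(z^{p-1}z')$ to the right. So $\mathcal I\to X$ is finite and unramified. The lines over one point are linearly independent, because
$$\Big(\sum z_i\Big)^{p-1}d\Big(\sum z_i\Big)\neq\sum z_i^{p-1}dz_i$$
for two or more independent variables.

**Proposition 3.1.1.** *The divisor $D_\xi$ has normal crossings. If $X=\mathbf P^r$, it is a union of independent hyperplanes $\lambda=0$, and $\xi(d\lambda)=\lambda^{p-1}d\lambda$ on the affine cone.*

*Proof.* The closure of the conormal lines of $D_\xi$ lies in $\mathcal I$. Over the henselization at $x$, this closure is a disjoint union of reduced divisors $B_i=\{s_i=0\}$. Each carries a line subbundle of $\Omega_X|_{B_i}$ which is generically its conormal bundle. Thus $ds_i=h_i\eta_i$ on $B_i$ with $\eta_i$ nowhere zero, and the singular locus of $B_i$ is $\{h_i=0\}$.

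Suppose this locus has a component, necessarily of codimension two in $X$, with ideal $I$. Since $s_i^{p-1}$ divides $\det\xi$, we have $s_i^{p-1}\notin I^{[p]}$. So $s_i$ has multiplicity two along this component, and its quadratic part is not a square. Then $B_i$ has two different limiting conormals there, a contradiction. Hence the $B_i$ are smooth. Their conormals at $x$ are independent.

On $\mathbf P^r$, let $\lambda$ be a tangent hyperplane to a component of $D_\xi$ at a general point. On the cone, $\xi(d\lambda)$ and $\lambda^{p-1}d\lambda$ have coefficients of degree $p-1$ and agree modulo the $p$-th power of a maximal ideal. So they are equal. Such $\lambda$ are independent, hence finite in number, and the component is a hyperplane. ∎

**Lemma 3.1.2.** *There is an open set $X^\circ$, containing $\{\det\xi\neq0\}$ and the generic points of all non-invariant divisors, such that every rational curve meeting $X^\circ$ is free.*

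*Proof.* Let $f\colon\mathbf P^1\to X$ be non-free, and let $Q=\mathcal O(a)^j\subset f^*\Omega_X$ be the part of maximal slope, so $a>0$.

Let $I$ be the ideal of the graph of $f$ in $\mathbf P^1\times X$. Modulo $I^p$, the pull-backs of $F^*f^*\Omega_X$ and $F^*\Omega_X$ agree. So $\xi$ maps $F^*Q$ to a bundle on $\mathbf P^1$ with graded pieces $\operatorname{Sym}^if^*\Omega_X\otimes f^*\Omega_X$, for $i<p$. Compare slopes. At $x=f(t)$, every $\omega\in Q(t)$ satisfies $\xi(\omega)\in\mathfrak m_x^{p-1}\Omega_X$, with leading term in $\operatorname{Sym}^{p-1}Q\otimes Q$.

In particular $\det\xi$ vanishes at $x$. Suppose that $x$ is a smooth point of its reduced zero divisor $\{z=0\}$. There $\det\xi$ is a unit times $z^i$ with $i\leq p-1$. This forces $j=1$, $i=p-1$ and $Q(t)=k\,dz$. Since $C\xi=1$, we get $(x,[dz])\in\mathcal I$. On a non-invariant divisor this fails at the general point. ∎

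### 3.2. Minimal rational curves

**Proposition 3.2.1.** *Suppose that $\det\xi$ vanishes somewhere. Then there are a $\mathbf P^r$-bundle $\pi\colon\mathcal P\to Z$, with $r\geq1$, and an étale map $\mathcal P\to X$, with the following properties.*

1. *The fibres of $\pi$, called leaves, are determined by their images in $X$.*
2. *$\mathcal P$ is open in the normalization $X_1$ of $X$ in $k(\mathcal P)$.*
3. *Every prime divisor in $X_1\setminus\mathcal P$ lies over an invariant divisor.*

Here $Z$ is smooth and the bundle is étale-locally trivial. It suffices to regard $Z$ as an algebraic space.

*Proof.* The divisor $-(p-1)K_X$ is effective and nonzero, so $X$ is uniruled. By Lemma 3.1.2 it has free rational curves. Fix a polarization, and let $M$ be a component of the scheme of free maps $\mathbf P^1\to X$ of minimal degree. These maps are birational onto their images. Let $d$ be their anticanonical degree.

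The universal curve over $M/PGL_2$ is smooth over $X$. It is proper over $X^\circ$: a limit cycle through a point of $X^\circ$ has a free component, which must be the whole cycle. Its Stein factorization $X_1^\circ\to X^\circ$ is therefore finite étale.

A point of $X_1^\circ$ over $x$ corresponds to a smooth connected projective family $\mathcal H$ of curves through $x$, of dimension $d-2$. Let $q\colon\mathcal C\to\mathcal H$ be the universal curve, $e\colon\mathcal C\to X$ the evaluation map, and $\Sigma$ the section contracted to $x$. Put
$$\psi=\omega_q|_\Sigma,\qquad h=\mathcal O(\Sigma)\otimes q^*\psi .$$
The polarization pulls back to a multiple of $h$. By bend-and-break, $e$ is quasi-finite over $X\setminus\{x\}$. Hence $\psi$ is positive on curves, and $h^{d-1}=\psi^{d-2}>0$.

*Step 1: the flat part.* For $f\in\mathcal H$, the space $H^0(f^*\Omega_X)$ embeds in $\Omega_X(x)$ and is $\xi$-stable. A fixed covector extends to a section along $f$ for all $f\in\mathcal H$ or for none. Indeed, this condition is open by étaleness and closed by semicontinuity.

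If $\det\xi(x)\neq0$, fixed covectors span $H^0(f^*\Omega_X)$, so this subspace is independent of $f$. Whenever it is independent of $f$, we obtain
$$0\to W\to e^*T_X\to\mathcal O^{n-r}\to0,$$
with $W$ of rank $r$ and ample on the fibres of $q$. Since $W$ contains the tangent line of the curve, $r\leq d-1$.

*Step 2: $\xi$ is bijective on $H^1(f^*\Omega_X)$ for general $f\in M$.* Let $M_0\subset M$ be affine open, and write $e$ also for evaluation on $M_0\times\mathbf P^1$. Serre duality gives
$$\Omega_{M_0}=H^1(e^*\Omega_X(-0-\infty)),$$
and $\xi$ acts on this group. A Čech cocycle $\alpha\in\Gamma(M_0\times\mathbf G_m,e^*\Omega_X)$ represents the $M_0$-component of the weight zero part of $de(\alpha)$. Taking this component commutes with $d$ and $C$. So the action is a Cartier splitting of $M_0$, and its linearization is generically bijective. The same follows for the quotient $H^1(e^*\Omega_X)$.

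*Step 3: Chern classes.* Let $x$ be general, and put $\mathcal E=q_*(W\otimes\omega_q)$ and $\mathcal A=q_*(W\otimes h^{-1})$. Restriction to $\Sigma$ and evaluation give
$$0\to\mathcal E\to\mathcal A\to\mathcal O^r\to0,\qquad 0\to q^*\mathcal E\to q^*\mathcal A\otimes h\to W\to0. \tag{3.2.1}$$
The bundle $T_{\mathcal H}$ is the quotient of $\mathcal A\otimes\psi$ by a rank two bundle with determinant $\psi$. Hence
$$-K_{\mathcal H}=(d-1)\psi+c_1(\mathcal E).$$
By Step 2, $\xi$ induces an injection $F^*\mathcal E^\vee\to\mathcal E^\vee$. Its determinant vanishes on a divisor $G$ of class $(p-1)c_1(\mathcal E)$.

We claim that $G=0$, and may assume $\dim\mathcal H>0$. Then $-K_{\mathcal H}$ is big, so $\mathcal H$ is uniruled. On a rational curve not contained in $G$, the bundle $\mathcal E$ is nef, so $T_{\mathcal H}$ is ample.

Take a rational curve $\ell$ of minimal degree through a point outside $G$. Its deformations through that point form a proper family covering $\mathcal H$. Bend-and-break gives $-K_{\mathcal H}\cdot\ell\leq d-1$. Thus $G\cdot\ell=0$, and all these curves avoid $G$. This proves the claim.

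Now $F^*\mathcal E\simeq\mathcal E$, so its Chern classes are torsion. By (3.2.1), $c(e^*T_X)=(1+h)^d$ numerically. Hence
$$c_{d-1}(e^*T_X)>0. \tag{3.2.2}$$
By deformation invariance, (3.2.2) holds at every point of $X_1^\circ$.

*Step 4: leaves.* Suppose the flat part is constant on $\mathcal H$. By (3.2.2), $r=d-1$. So $W$ has type $\mathcal O(2)\oplus\mathcal O(1)^{r-1}$ on every curve of $\mathcal H$.

We now follow Mori's argument [Mo], [Ko, V.3]. The curves are immersed, and the tangent map $\mathcal H\to\mathbf P(W_x)$ is étale, hence an isomorphism. So $\mathcal C$ is the blow-up of $\mathbf P^r$ at a point, and $e$ factors through a map $\iota\colon\mathbf P^r\to X$.

The $n-r$ flat forms descend to $\mathbf P^r$, and so does $W$. The map $d\iota\colon T_{\mathbf P^r}\to W$ is injective at the origin, and both bundles have degree $r+1$. Thus $\iota$ is an immersion with trivial normal bundle. It is étale onto the normalization of its image, so it is birational onto the image because $\chi(\mathcal O_{\mathbf P^r})=1$.

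Such immersions are unobstructed. Let $Z$ parametrize those that meet $X^\circ$ and whose lines belong to $M$, modulo reparametrization. It is separated, since an immersion is determined by its image cycle. The universal family $\mathcal P$ is étale over $X$ and birational to $X_1^\circ$. Zariski's main theorem gives (2).

*Step 5: non-invariant divisors.* Let $x$ be a general point of a non-invariant divisor $B=\{z=0\}$, and consider $\mathcal H$ over $x$. We must show that the corresponding point of $X_1^\circ$ lies in $\mathcal P$. This is clear if $\det\xi(x)\neq0$. It is also clear if the corresponding component of the preimage of $B$ in the universal curve dominates $M/PGL_2$, since a general curve is a line in a leaf.

In the remaining case, that component is pulled back from a divisor in $M/PGL_2$. The differential of its equation gives a section of $f^*\Omega_X$ with value proportional to $dz$ at $x$, for every $f\in\mathcal H$.

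For each $i$, the composite of $\xi^i$ with $\Omega_X\to\Omega_B$ is generically surjective. Indeed, $C^i$ of the induced top form on $B$ is nonzero. So the fixed covectors at $x$ span a hyperplane not containing $dz$. It follows that $H^0(f^*\Omega_X)$ is spanned by $dz$ and fixed covectors. It is therefore independent of $f$, and Step 4 applies. ∎

## 4. Fibrations by projective spaces

Keep the notation of Proposition 3.2.1, and let $W$ be the tangent space to the leaves. By §2.3, $W^\perp$ is spanned by fixed forms coming from $Z$.

Along a horizontal invariant divisor in $\mathcal P$, these forms are independent and have no residue. So that divisor is generically smooth over $Z$. By Proposition 3.1.1, the preimage of $D_\xi$ in the geometric generic leaf consists of $j\geq0$ independent hyperplanes.

### 4.1. Leaves near an invariant divisor

Assume $j\geq1$. Let $B$ be an invariant divisor with valuation $v$. Choose a uniformizer $z_1$ and units $z_2,\dots,z_n$ such that the $d\log z_i$ form a basis of $\Omega_v$.

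Let $L$ be a complete algebraically closed extension of $(K,v)$ with value group $\mathbf R$ and residue field $\kappa$. Let $y\in X(L)$ be the tautological point, and let $\iota\colon\mathbf P^r_L\to X_L$ be a leaf through $y$. Remove one of the $j$ hyperplanes. On the complement, choose affine coordinates $\epsilon_1,\dots,\epsilon_r$ centred at $y$ whose differentials at $y$ are fixed by $\xi$.

**Proposition 4.1.1.** *We have $z_i\circ\iota\in z_i(y)\,\mathcal O_L[[\epsilon]]$ for all $i$.*

*Proof.* It suffices to check this on lines $\epsilon=tu$, where $u\in\mathcal O_L^r$ has coordinates with residues independent over $\mathbf F_p$. For $c\in L^\times$, put $f(t)=\iota(ctu)$. Over $L[t]$ we have
$$0\to L[t]^{n-r}\to f^*\Omega_X\to L[t]^r\to0 .$$
The first term has a basis of fixed forms $\omega_a$, and the last has the basis $d\epsilon_i$. By Proposition 3.1.1, $\xi$ acts on the last term by
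$$\nu\mapsto\Xi(t)\nu^{(p)},\qquad\Xi(t)=\sum_{l<p}\Xi_lt^l,\qquad\Xi_0=1 .$$
The identity $C\xi=1$ gives, for constant $\nu$,
$$\langle\Xi_{p-1}\nu^{(p)},u\rangle=c^{p-1}\langle\nu,u\rangle^p. \tag{4.1.1}$$
The other invariant hyperplanes have equations $1+\sum a_i\epsilon_i$ with $a_i\in\mathbf F_p$. So $f$ avoids $D_\xi$ on the closed unit disc if $|c|<1$.

**Claim.** *If $|c|<1$ and $\Xi$ is integral, then $f$ extends over $\mathcal O_L\langle t\rangle$ with constant reduction, and $\Xi$ reduces to $1$.*

The matrix $\Xi$ is integral for small $|c|$. The last assertion of the claim shows that the largest such $|c|$ cannot be less than $1$. So the claim applies for every $|c|<1$. Then $z_i\circ f\in\mathcal O_L\langle t\rangle$, and $z_1\circ f$ has no zeros on the disc. Letting $|c|\to1$ proves the proposition.

*Step 1: $f$ extends.* Suppose not, and write $f=(f_0:\dots:f_N)$ with coprime polynomials. Then $\max|f_i(t)|$ is not constant on the unit disc. Choose a point $t_1$ where it is minimal, and the largest disc around $t_1$ on which it is constant. Parametrize this disc by $t=t_1+b\tau$, with $|b|<1$. On it, $f$ extends and has a nonconstant reduction $g$.

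Let $\mathcal M=f^*\Omega_X$ over $\mathcal O_L\langle\tau\rangle$. Consider the operator $\varphi\mapsto C\varphi\xi$ on $\operatorname{Hom}(\mathcal M,\mathcal O_L\langle\tau\rangle d\tau)$. Its reduction has a nonzero fixed point: write $g=F^i\circ g_0$ with $dg_0\neq0$, and take $dg_0\circ\xi^i$.

Lift this fixed point to a map $\varphi$ taking polynomial values on a basis of $f^*\Omega_X$ over $L[t]$. All its iterates $\varphi_e$ are integral with nonzero reduction.

For large $e$, the map $\varphi_e$ kills the $\omega_a$, since $C$ is locally nilpotent on polynomial forms. From then on $\varphi_e=w_e\,d\tau$ with $w_e\in L[\tau]^r$, and $\deg w_{e+1}\leq(\deg w_e)/p$. So eventually $w_e$ is constant, and
$$|w_{e+1}|^p\leq|b|^{p-1}|w_e|.$$
Hence $\limsup|w_e|\leq|b|$. Let $|\beta|$ be the largest Gauss norm on the image of $\mathcal M$ in $L\langle\tau\rangle^r$. Since $\varphi_e$ has nonzero reduction, $|\beta b|\geq1$.

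Let $N\subset\mathcal O_L^r$ be generated by the coefficients of the elements of this image, divided by $\beta$. Its image $\bar N$ in $\kappa^r$ is nonzero. Write $\Xi(t_1+s)=\sum_{l<p}\Xi'_ls^l$. The exponents $pi+l$ are distinct for distinct $(i,l)$, so stability of $\mathcal M$ under $\xi$ gives
$$\beta^{p-1}b^l\,\Xi'_l\nu^{(p)}\in N\qquad(\nu\in N).$$
For $l<p-1$, it follows that $\bar\Xi'_l\bar\nu^{(p)}=0$. For $l=p-1$, it follows that $\Xi_{p-1}\nu^{(p)}\in N$. Evaluating $\bar\Xi$ at $t=0$, we obtain
$$\bar\nu^{(p)}=\bar t_1^{\,p-1}\,\bar\Xi_{p-1}\bar\nu^{(p)}\in\bar N .$$
So $\bar N$ is stable under Frobenius, and contains a nonzero vector of $\mathbf F_p^r$. By the last display and (4.1.1), that vector is orthogonal to $\bar u$. This contradicts the choice of $u$.

*Step 2: the reduction $\bar f$ is constant.* The point $\bar f(0)$ lies over the generic point of $B$. A local equation of a branch of $D_\xi$ has no zeros on a residue disc, so its absolute value there is constant. Hence any branch through a point of $\bar f$ contains the germ of $\bar f$. Thus $\bar f$ lies in $B$ and avoids the singular locus of $D_\xi$.

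Now let $\mathcal M=f^*\Omega_X(\log D_\xi)$ over $\mathcal O_L\langle t\rangle$. At the Gauss point $\xi$ is bijective on $\mathcal M$, so this lattice consists of the vectors with bounded $\xi$-orbit. In particular the $\omega_a$ lie in $\mathcal M$. Their reductions are independent at $t=0$, hence everywhere. The quotient by them is a vector bundle. It equals $\mathcal O_L\langle t\rangle^r$, by the same characterization at the Gauss point.

The derivative of $f$ kills the $\omega_a$ and equals $cu$ on the quotient. So $d\bar f=0$.

Suppose that $\xi$ kills a nonzero vector in the fibre of $\bar{\mathcal M}$ at $t_0$. Its image $\nu\in\kappa^r$ is nonzero. Extend the vector to a local logarithmic form on $X_\kappa$. Since $d\bar f=0$, applying $\xi$ and pulling back gives a section vanishing to order at least $p$ at $t_0$. Thus $\bar\Xi(t)\nu^{(p)}$ is divisible by $(t-t_0)^p$. It has degree less than $p$, so it is zero. This contradicts $\Xi_0=1$.

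So $\xi$ is bijective on the logarithmic cotangent bundle all along $\bar f$. Apply Lemma 2.4.1 to the induced Cartier splitting on an open subset of $B$. It shows that $\bar f$ is constant.

*Step 3: $\bar\Xi=1$.* Since $\bar f$ is constant, $\bar{\mathcal M}$ has a basis of fixed sections. So there is a polynomial matrix $J=\sum J_it^i$ with $J_0=1$ and $J=\bar\Xi J^{(p)}$. Comparing coefficients gives $J_{pi}=J_i^{(p)}$. As $J$ is a polynomial, $J=1$. Hence $\bar\Xi=1$. ∎

### 4.2. Absence of ramification

**Proposition 4.2.1.** *The map $X_1\to X$ is étale.*

*Proof.* By purity, it suffices to exclude ramification over an invariant divisor $B$. Let $X_2$ be the Galois closure of $X_1$ over $X$. Suppose that $g\neq1$ lies in the inertia group of a divisor $B_2$ over $B$.

Then $g$ moves some leaf through the generic point to a different leaf. We obtain two fibrations $\pi,\pi'\colon X_2\dashrightarrow Z$. Since $\mathbb V$ is unramified at $B$, the two leaves have the same tangent space $W$. Their formal germs are different. The leading term of the difference is a nonzero tensor
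$$\gamma\in\operatorname{Sym}^\mu W^\vee\otimes(T_X/W),\qquad\mu\geq2 .$$
We measure regularity using the lattices induced by $T_X(-\log D_\xi)$.

Over non-invariant divisors $\gamma$ is regular, because both leaves belong to $\mathcal P$. Suppose $j\geq1$. By Proposition 4.1.1, over an invariant divisor both formal leaves are graphs of integral power series in the coordinates $z_i/z_i(y)-1$. So $\gamma$ is regular there too. Moreover $\gamma$ vanishes at $B_2$, since $g$ carries one series to the other and acts trivially on the residue field.

Let $P$ be the geometric generic leaf of $\pi$, and $\tilde P$ a normalized component of its preimage in $X_2$. In all cases, including $j=0$, the tensor $\gamma$ is regular on $\tilde P$. The map $\pi'|_{\tilde P}$ is nonconstant. Factor out of it the largest possible power $F^i$ of Frobenius.

A fixed form $\omega\in W^\perp$ is $d\log u$, where $u$ is a function on an étale cover of the target of $\pi'$. On a cover of $\tilde P$ we have $u=a^{p^i}$. Hence $\mu=p^i$ and, up to sign,
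$$\omega(\gamma)=\eta^{p^i},\qquad\eta=d\log a .$$
For some $\omega$ this is nonzero.

The form $\eta$ is a regular section of the pull-back of $\Omega_P(\log D_\xi)$ to $\tilde P$. If $j=0$, this bundle embeds in a sum of negative line bundles, a contradiction. If $j\geq1$, then
$$\Omega_P(\log D_\xi)=\mathcal O^{j-1}\oplus\mathcal O(-1)^{r+1-j}.$$
So $\eta$ is a constant combination of the forms $d\log(\lambda_l/\lambda_0)$, where the $\lambda_l$ define the invariant hyperplanes. Since $C\eta=\eta$, the coefficients lie in $\mathbf F_p$.

Thus $\eta$ is a nonzero $\xi$-fixed element of $W^\vee$. Such an element does not vanish at $B_2$. This contradicts the vanishing of $\gamma$ there. ∎

## 5. Torus actions

Replace $X$ by $X_1$. Then $\mathcal P$ is open in $X$, and all divisors in its complement are invariant. Put $K_Z=k(Z)$. Write the geometric generic leaf as $\mathbf P(V)$, with its tensor $m$ from §2.3.

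### 5.1. Invariant valuations are Gauss valuations

**Proposition 5.1.1.** *Let $v$ be invariant and nontrivial on $K_Z$, and extend it to $K\bar K_Z$. There is a basis $x_0,\dots,x_r$ of $V^\vee$ in which $m$ is integral and $v$ is the Gauss valuation in the $x_i/x_0$.*

*Proof.* By Lemma 2.2.1, $\mathcal O_v$ is essentially log smooth over the valuation ring of $K_Z$ [Ka]. Log smoothness is preserved by saturated base change. Hence the derivations of $K\bar K_Z/\bar K_Z$ satisfying $|\partial f|\leq|f|$ form the base change $W_v$ of the lattice $W\cap\Omega_v^\vee$. This lattice is spanned by fixed vectors.

After a finite base change, the valuation ring becomes essentially smooth, with regular residue field extension. All lattices below are defined at such a finite level.

Extend $v$ to $\hat K=\bar K_Z(V)$ as a Gauss valuation in one linear form. Write $\hat{\mathcal O}$, $\hat{\mathfrak m}$ and $\hat k$ for the valuation ring, its maximal ideal and the residue field. Let $\Lambda\subset V\otimes\hat K$ be the lattice of derivations with $|\partial f|\leq|f|$. It contains the Euler field $y$, and $\Lambda/\hat{\mathcal O}y=W_v\otimes\hat{\mathcal O}$. Put $\Lambda_0=\Lambda\cap V$, a lattice in $V$.

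The module $N=\Lambda^{(p)}+\hat Ky^{(p)}$ is preserved by the canonical connection $\nabla_u$, for $u\in\Lambda$. It contains $m(y,\dots,y,u')$ for all $u'\in\Lambda$, because $v$ is invariant. Differentiating $p-1$ times, with constant vectors first, gives
$$m(\Lambda,\Lambda_0,\dots,\Lambda_0)\subset N. \tag{5.1.1}$$

Next, $V\cap(\Lambda+\hat Ky)=\Lambda_0$. Indeed, suppose $u+ay\in V$ with $u\in\Lambda$. Choose a nonzero linear form $x$ killed by this vector. Then $a=-u(x)/x$ is integral. Since $\bar K_Z$ is perfect, we also get $V^{(p)}\cap N=\Lambda_0^{(p)}$. By (5.1.1), $m$ is integral on $\Lambda_0$.

Let $u_i$ be a basis of $\Lambda_0$, with dual basis $x_i$. Let $I\subset I'\subset\Lambda_0\otimes\hat k$ be the kernels of the maps to $\Lambda\otimes\hat k$ and to $W_v\otimes\hat k$. We show that $\Lambda=\Lambda_0\otimes\hat{\mathcal O}$.

Suppose $I=I'$. Then (5.1.1) shows that $I$ is an ideal of $\bar m$. By Lemma 2.3.2, it is defined over the algebraically closed residue field of $\bar K_Z$. But by the definition of $\Lambda_0$, it contains no nonzero vector over that field. So $I=0$, as required.

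Suppose $I\neq I'$. Then $y\equiv\sum a_iu_i$ modulo $\hat{\mathfrak m}\Lambda$, with $a_i$ integral. Applying this to $x_i$ gives $x_i-a_i\in\hat{\mathfrak m}x_i$, so $x_i$ is integral. Then $u(x_i)$ is integral for all $u\in\Lambda$, and again $\Lambda=\Lambda_0\otimes\hat{\mathcal O}$.

In both cases $y\in\Lambda_0\otimes\hat{\mathcal O}$, so the $x_i$ are integral. The $u_i$ induce derivations of $\hat k$ dual to their residues. These residues are therefore algebraically independent. ∎

If $v$ is trivial on $K_Z$, adjoin a variable $\varpi$ to both fields. Set $\xi(d\log\varpi)=d\log\varpi$, and extend $v$ monomially with $v(\varpi)=1$. The proposition then applies to this extension.

### 5.2. An action of the multiplicative group

**Proposition 5.2.1.** *After a finite étale cover, $X$ has a $\mathbf G_m$-action that fixes every invariant valuation. It preserves the leaves and acts on each with exactly two weights, $0$ and $1$.*

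*Proof.* We first construct a finite unramified $PGL(V)$-equivariant map $\mathcal J\to\mathcal T$ whose image contains $m$. We also construct an equivariant family on $\mathcal J$ of idempotents of $V$, different from $0$ and $1$.

*Case 1: $m$ has a nonzero proper ideal.* Let $\mathcal J$ be the scheme of ideals of that dimension. For an ideal $I$, the splitting $\xi$ preserves the forms on $\operatorname{Sym}I^\perp$. It induces a relative Cartier splitting of $\operatorname{Sym}V^\vee$ over this subring, and hence a relative Frobenius splitting.

That Frobenius splitting restricts to a canonical retraction $V^\vee\to I^\perp$. Explicitly, choose relative linear coordinates $z_1,\dots,z_s$, and let $J$ be the determinant of the relative $\xi$. The retraction sends $x$ to the coefficient of $(z_1\cdots z_s)^{p-1}$ in $xJ$. This gives the idempotent.

*Case 2: $m$ has no nonzero proper ideal.* If $m$ had a limit under a nontrivial one-parameter subgroup, the sum of all weight spaces except the lowest would be an ideal. By the Hilbert–Mumford criterion [GIT], $m$ is stable.

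Every invariant function on $\mathcal T$ gives a regular function on $\mathcal P$. By Proposition 5.1.1 it extends to $X$, so it is constant. Hence $m$ lies in the closed orbit of some $m_0\in\mathcal T(k)$, with finite stabilizer $\Gamma$.

The group scheme $\Gamma$ contains no $\alpha_p$. To see this, let $w$ be a vector field with $w^p=0$ that preserves the splitting. Its Lie derivative kills the image of $\xi$. So $d(\omega(w))=0$ for every fixed form $\omega$. Formula (2.3.1) gives $\omega(w)=0$, and thus $w=0$.

The preimage of $\Gamma^0$ in $GL(V)$ is connected and contains no $\alpha_p$. It is therefore diagonalizable [DG, IV, §3, 3.7], and commutes with a nontrivial idempotent. Take $\mathcal J=PGL(V)/\Gamma^0$.

In both cases $\mathcal J$ induces a finite unramified $Z$-scheme. A dominant component $Z_1$ of it is étale over $Z$. We claim that $\mathcal P\times_ZZ_1$ extends to an étale cover of $X$.

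Let $v$ be the valuation of a divisor outside $\mathcal P$. Its inertia group acts on the model $\mathbf P(\Lambda_0)$ from Proposition 5.1.1. It acts trivially on the special fibre, whose function field is the residue field of $v$. The points of $\mathcal J$ over $m$ are integral by finiteness, and they have distinct reductions by unramifiedness. So inertia fixes them. Purity proves the claim.

Pass to this cover. The idempotent $\mathsf e$ defines an action of $\mathbf G_m$ on $\mathcal P$ by $t\mathsf e+(1-\mathsf e)$. For every invariant valuation, $\mathsf e$ is integral on $\Lambda_0$, because $\mathcal J$ is finite over $\mathcal T$. So the action preserves the corresponding Gauss valuation. If the valuation is trivial on $K_Z$, use the remark after Proposition 5.1.1.

Finally, let $H$ be very ample on $X$, and linearize $H|_{\mathcal P}$. Choose an eigenvector $s_0\in H^0(\mathcal P,H)$. The subspace $H^0(X,H)$ is defined by inequalities on the numbers $v_B(s/s_0)$, for the divisors $B$ outside $\mathcal P$. It is therefore stable, and the action extends to $X$. ∎

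### 5.3. The toric structure

A valuation on a split toric fibration over $A$ is *toric* if it is trivial on $k(A)$ and monomial in the characters of the torus.

**Theorem 5.3.1.** *Every smooth projective variety with a Cartier splitting has a finite étale Galois cover which is a split toric fibration over an ordinary abelian variety, with all invariant valuations toric.*

*Proof.* Suppose $\det\xi$ vanishes nowhere. By [MS, Theorem 2], $X$ has an ordinary abelian variety as an étale cover. The fixed forms are regular, so there are no invariant valuations.

Otherwise, pass to a cover as in Proposition 5.2.1 and argue by induction on $n$. Let $P_0,P_1\subset\mathcal P$ be the two fixed subbundles. The closure of $P_0$ is a smooth fixed component, and all its normal weights are equal to $1$ for a suitable orientation of the action.

By [BB], its open attracting cell is a vector bundle. Removing the zero section gives an open set $X^*\subset X$ which is a $\mathbf G_m$-torsor over a smooth projective variety $S$ of dimension $n-1$. A divisor outside $X^*$ is either invariant or the closure of $P_0$ or $P_1$.

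Let $\xi'$ be the weight zero component of $\xi$. It is a Cartier splitting and an affine combination of translates of $\xi$. So every $\xi$-invariant valuation is $\xi'$-invariant. Apply (2.3.1) to the generating vector field $w$. This gives $\xi'(\omega)(w)=\omega(w)^p$ for forms $\omega$ of weight zero. Hence $\xi'$ descends to $S$.

By induction, an étale cover of $S$ is a split toric fibration over an abelian variety $A$, with all invariant valuations toric. Since $X$ is birational to $S\times\mathbf P^1$, this cover induces an étale cover $Y$ of $X$. The group $\mathbf G_m(k)$ is divisible, so it still fixes the invariant valuations of $Y$.

Every line bundle on the cover of $S$ is a toric divisor plus a pull-back from $A$. So the part of $Y$ in $X^*$ over the open orbit is a torsor $U\to A$ under a split torus $T$.

Let $v$ be $\xi$-invariant. By Lemma 2.2.1, its restriction to the cover of $S$ is trivial or invariant, hence toric. Since $v$ is fixed by $\mathbf G_m$, it is monomial in the remaining character. Thus $v$ is toric. The divisors coming from $P_0$, $P_1$ and the boundary of the cover of $S$ are toric as well. So every prime divisor of $Y\setminus U$ is toric.

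The map $U\to A$ extends to a morphism $a\colon Y\to A$. An ample divisor $H$ on $Y$ is linearly equivalent to a combination of toric divisors and a pull-back from $A$. Therefore, up to a twist from $A$, the sheaf $a_*\mathcal O(lH)$ is the sum of the character line bundles indexed by the lattice points of $lQ$, for a fixed polytope $Q$. Taking relative Proj gives $Y=U\times^TP$.

The variety $A$ is ordinary by induction. Since $\pi_1(Y)=\pi_1(A)$, a further isogeny makes the cover Galois. ∎

## 6. Quotients by finite groups

### 6.1. Permutation modules

**Lemma 6.1.1.** *Let $G$ be a finite $p$-group and $V$ a finite-dimensional $kG$-module. If $V$ has a $G$-invariant tensor $m$ satisfying (2.3.2), then $V$ is a permutation module.*

*Proof.* The hypothesis passes to subgroups and to direct summands. We use induction on $|G|$, and may assume that $V$ is indecomposable of dimension greater than one.

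For $0\neq u\in V^G$, consider $L_u=m(u,\dots,u,-)\colon V\to V^{(p)}$. It defines a $G$-equivariant $p^{-1}$-linear endomorphism of $V$ that fixes $u$. By Fitting's lemma, this endomorphism is bijective. So $\det L_u$ is a homogeneous polynomial of positive degree on $V^G$ with no nontrivial zero. Hence $\dim V^G=1$.

The fixed vectors of this endomorphism form an $\mathbf F_p$-structure on $V$ containing $u$. In it, choose $w\notin ku$ that is $G$-fixed modulo $u$. Then $gw=w+\chi(g)u$ for a nonzero homomorphism $\chi\colon G\to\mathbf F_p$. Put $H=\ker\chi$. In $\operatorname{Sym}^{p-1}V$ we have $\sum_{a\in\mathbf F_p}(w+au)^{p-1}=-u^{p-1}$. Therefore
$$L_u=-\operatorname{Tr}_H^G\,m(w,\dots,w,-).$$
So the identity of $V$ is a transfer from $H$. By Higman's criterion, $V$ is a summand of $\operatorname{Ind}_H^GV$, which is a permutation module by induction. Transitive permutation modules of a $p$-group are indecomposable, so Krull–Schmidt finishes the proof. ∎

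### 6.2. Stable toric boundaries

**Proposition 6.2.1.** *Let $Y\to A$ be a smooth projective split toric fibration over an abelian variety. Suppose that a finite $p$-group $G$ acts on $Y$, preserving a Cartier splitting $\xi$ and a union $D$ of invariant boundary components. Then $Y$ has a structure of toric fibration whose boundary contains $D$ and is preserved by $G$.*

*Proof.* The map to $A$ is the Albanese map, so $G$ respects it. Let $x_\rho$ be the sections defining the boundary components. Locally on $A$ they are the variables of the Cox algebra, to which the relative $\xi$ extends canonically by Lemma 2.3.1. Every section of a line bundle on $Y$ is a sum of monomials in the $x_\rho$, with coefficients that are sections of line bundles on $A$.

Measure degrees against a $G$-invariant polarization. A nonzero section of degree zero is constant. Call a variable *frozen* if it defines a component of $D$. For such a variable, $\xi(d\log x_\rho)-d\log x_\rho$ is a regular relative form of weight zero, so it vanishes. Thus $\xi(dx_\rho)=x_\rho^{p-1}dx_\rho$.

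For a line bundle class $c$, let $V_c$ be the span of the non-frozen variables of class $c$. We first change variables so that $G$ permutes the spaces $V_c$. We proceed by descending induction on the degree $e$.

Suppose the variables of degree greater than $e$ have been dealt with. Setting the non-frozen ones to zero gives a $G$-invariant relative Cartier splitting on $\mathcal S[z_1,\dots,z_s]$. Here the $z_i$ are the non-frozen variables of degree $e$. The algebra $\mathcal S$ is generated by the frozen variables and all sections of degree less than $e$. Both $\mathcal S$ and $\mathcal S[z]$ are $G$-stable.

An element of $G$ changes the system $z$ by a constant linear substitution and a translation. The translations have the form $z'_i=z_i-Q_i$, where $Q_i\in\mathcal S$ is a global section of the class of $z_i$. Put
$$J=\det\big(\xi(dz_i)(\partial/\partial z_j)\big),$$
and write $[\,\cdot\,]$ for the coefficient of $(z_1\cdots z_s)^{p-1}$. We claim that exactly one translate of $z$ satisfies
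$$[z_lJ]=0\qquad(l=1,\dots,s). \tag{6.2.1}$$

The entries of the matrix have degree at most $p-1$ in $z$. The identity $C\xi=1$ gives $[J]=1$. Moreover $[\,\cdot\,]$ is translation invariant on polynomials of $z$-degree at most $s(p-1)+1$.

Translation subtracts $\sum_\rho(\partial_\rho Q_i)^p\,\xi(dx_\rho)(\partial/\partial z_j)$ from the $(i,j)$ entry. Frozen variables contribute nothing to this sum. Each other $x_\rho\in\mathcal S$ has degree less than $e$, so its contribution has $z$-degree at most $p-2$. Terms of the determinant with two such contributions do not affect the coefficient in (6.2.1). Hence
$$[z'_lJ']=[z_lJ]-Q_l+\ell(Q)_l,\qquad\ell(Q)_l=\sum_{i,\rho}b_{li\rho}\,(\partial_\rho Q_i)^p,$$
where $\rho$ runs over the non-frozen variables of $\mathcal S$. The $b_{li\rho}\in\mathcal S$ are global sections independent of $Q$.

The operator $\ell$ is additive. Its iterate $\ell^\nu(Q)$ is a combination, with global sections as coefficients, of the $(\partial_\rho Q_i)^{p^\nu}$. These have degree $p^\nu(e-\deg x_\rho)$, which exceeds $e$ for large $\nu$. So $\ell$ is nilpotent and $1-\ell$ is bijective. This proves the claim.

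Condition (6.2.1) is preserved by constant linear substitutions, and it does not depend on coordinates in $\mathcal S$. So $G$ permutes the resulting spaces $V_c$. This completes the descending induction.

Let $G_c$ be the stabilizer of $c$. Since $H^2(G_c,k^\times)=0$, it acts linearly on $V_c$. Setting all other variables to zero gives a $G_c$-invariant tensor $m$ on $V_c^\vee$. By Lemma 6.1.1, $V_c$ has a basis permuted by $G_c$.

Choose such a basis for one class in each $G$-orbit, and transport it by $G$. Together with the frozen variables, these bases form a new system of Cox coordinates. They define the required boundary. ∎

### 6.3. The criterion

*Proof of (1)⇔(2)⇔(3) in Theorem 1.* Assume (1), and choose a Cartier splitting compatible with $D$. Take $Y\to X$ as in Theorem 5.3.1. The components of the preimage of $D$ are invariant, so they are boundary components. Proposition 6.2.1, applied to a Sylow $p$-subgroup $G_p$, gives (2).

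Assume (2), with boundary $E$. By [AWZ1, Theorem 5.1.1], the pair $(Y/G_p,E/G_p)$ satisfies (3).

Assume (3). The same theorem gives a Cartier splitting on $X'$ compatible with $E$, and hence with the preimage of $D$. Pull it back to a Galois closure, and average over the cosets of the subgroup corresponding to $X'$. Their number is prime to $p$. The average descends to $X$, which proves (1). ∎

*Proof of Theorem 3.* Suppose the quotient is $F$-liftable. Apply the proof of Proposition 6.2.1 to $A\times\mathbf P(V)$ and $G_p$. All variables have class $\mathcal O(1)$, so we obtain a basis of $V^\vee$ permuted by $G_p$ up to scalars. A $p$-group has no nontrivial characters over $k$, so $V$ is a permutation module for $G_p$. Conversely, a permutation basis gives a boundary as in Theorem 1(2). ∎

## 7. Liftings to the Witt vectors

### 7.1. Unobstructedness

By [AWZ1, 3.3.1 and 3.3.2], the obstruction to extending a Frobenius lifting from $W_n(k)$ to $W_{n+1}(k)$ lies in $H^1(T_X(-\log D)\otimes B^1)$. When it vanishes, the extensions form a torsor under $H^0(T_X(-\log D)\otimes B^1)$.

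**Lemma 7.1.1.** *Let $(\tilde X,\Phi)$ be a projective Frobenius lifting over $W(k)$. Let $\tilde L$ be a line bundle with an isomorphism $\Phi^*\tilde L\simeq\tilde L^p$ lifting the canonical one. Then every section of $L$ lifts to $\tilde L$.*

*Proof.* We show by induction on $n$, for all such bundles at once, that a section $s$ modulo $p^n$ lifts modulo $p^{n+1}$. Write $\Phi^*s=s^p+ps'$. The term $s^p$ lifts canonically, and $ps'$ lifts by induction. So the obstruction to lifting $s$ is killed by $F^*\colon H^1(L)\to H^1(L^p)$. This map is injective because $X$ is Frobenius split. ∎

*Proof of Theorem 2.* The case $n=1$ is understood for $F$-liftable pairs, so we may use Theorem 1(2). After an isogeny, $Y$ is a split toric fibration. Write $E=\sum E_\rho$ for its boundary, and $D$ also for the preimage of $D$.

Obstructions commute with étale pull-back. Pull-back to $X'=Y/G_p$ is injective on cohomology, since its degree is prime to $p$. It is therefore enough to prove unobstructedness on $X'$.

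Use the Serre–Tate lifting of $A$ and the canonical liftings of line bundles, as in [AWZ1, Lemma 3.3.9]. They give a Frobenius lifting $(\tilde Y,\tilde E,\Phi_0)$ over $W(k)$, with $\Phi_0^*x_\rho=x_\rho^p$. The bundle $T_Y(-\log E)$ is trivial on a Frobenius split Galois étale cover. So
$$H^*(Y,T_Y(-\log E)\otimes B^1)=0. \tag{7.1.1}$$
Thus this lifting is unique. It has no infinitesimal automorphisms, since $F^*$ is injective on vector fields. Hence the action of $G_p$ lifts to it.

Let $g=(g_\rho)$ be a $G_p$-invariant family of sections $g_\rho\in H^0(\tilde Y,p\tilde E_\rho)$, with $g_\rho=0$ for $E_\rho\subset D$. The formula
$$\Phi_g^*x_\rho=x_\rho^p+pg_\rho$$
defines a Frobenius lifting over the one on the abelian scheme, compatible with $D$. On the open orbit, it is $\Phi_0$ multiplied by $\prod_\rho v_\rho(1+pg_\rho/x_\rho^p)$, where $v_\rho$ is the cocharacter of $E_\rho$. So it is equivariant and descends to $X'$.

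We show by induction on $n$ that every Frobenius lifting of the pair on $X'$ over $W_n(k)$ is the reduction of some $\Phi_g$. Consider the sequence
$$0\to T_Y(-\log E)\to T_Y(-\log D)\to\bigoplus_{E_\rho\not\subset D}\mathcal O_{E_\rho}(E_\rho)\to0 .$$
Tensor it with $B^1$, and use (7.1.1) and $H^*(B^1)=0$. We get an equivariant isomorphism
$$H^0(Y,T_Y(-\log D)\otimes B^1)\simeq\bigoplus_{E_\rho\not\subset D}H^0(Y,\mathcal O(E_\rho)\otimes B^1).$$
The invariant Frobenius splitting makes the right side an equivariant direct summand of $\bigoplus H^0(Y,pE_\rho)$. So each invariant class is represented by an invariant family $\bar g'$.

This family lifts to an invariant family $g'$ over $W(k)$. To see this, apply Lemma 7.1.1 to the quotients of $\tilde Y$ by the stabilizers of the $E_\rho$. Replacing $g$ by $g+p^{n-1}g'$ keeps the lifting over $W_n(k)$ and changes its extension to $W_{n+1}(k)$ by the given class. This completes the induction.

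All obstructions on $X'$, and hence on $X$, therefore vanish. An ample line bundle lifts along the resulting formal Frobenius lifting [AWZ1, Proposition 3.3.1(d)]. Grothendieck's existence theorem makes the lifting projective. ∎

Theorem 2 gives (1)⇒(4), and the converse is immediate. This completes the proof of Theorem 1.

### 7.2. Powers of Frobenius

The theorem does not extend to liftings of a power of Frobenius, which are considered in [T, Question 5.44].

**Example 7.2.1.** Let $\tilde A$ be an elliptic curve over $\mathbf Z/p^2$ with supersingular reduction $A$. Let $\tilde{\mathcal V}$ be an extension of $\mathcal O$ by $\mathcal O$ with nonsplit reduction $\mathcal V$. Put $\tilde X=\mathbf P(\tilde{\mathcal V})$.

For sufficiently divisible $N$ we have $F_A^{2N}=[p^N]$, and $[p^N]^*\tilde{\mathcal V}$ is trivial. So $F_X^{2N}$ factors as $X\to\mathbf P^1\times A\to X$, and the second map lifts. The component $X\to\mathbf P^1$ has the form $(s_0^p:s_1^p)$, because $F_A^{2N-1}$ already trivializes $\mathcal V$. Such a map lifts as well. Thus $F_X^{2N}$ lifts to $\tilde X$.

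Connected étale covers of $A_{\overline{\mathbf F}_p}$ have degree prime to $p$, so $\mathcal V$ stays nonsplit on them. Hence no finite étale cover of $X$ is a toric fibration over its Albanese variety in the sense of [AWZ1].
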